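\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\CR}{CR}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ED}{ED}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\mathbf z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SL}{\mathrm{SL}_2(\C)}
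\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{Renormalised multipoint functions of CLE$_4$ gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nested CLE$_4$ in a simply connected domain with any number $n$ of
marked points. We determine the renormalised probability that the points lie on
the outermost gasket, on a common gasket, or on gaskets in any prescribed
topological arrangement. The generating function of these quantities is an
isomonodromic tau function with traceless $\SU$ monodromy, and each of them is
recovered from it by a superexponentially convergent expansion.

For $n=2$ this gives back the formulas of Aru and Lupu. For $n=3$ we obtain
elementary closed formulas in terms of hyperbolic distances. The proofs combine
a Riemann--Hilbert problem with unitary boundary values, the SLE$_4(-2)$
exploration and two-valued sets of the Gaussian free field.
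\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

Conformal field theory describes critical planar models through their
correlation functions \cite{BPZ}. Schramm--Loewner evolutions and conformal loop
ensembles describe them through their interfaces \cite{Sch,She,SW}. The two
descriptions meet in the connectivity functions, that is, in the renormalised
probabilities that given points belong to the same cluster.

On the sphere, the three-point functions of CLE were computed in \cite{ACSW}. In
a domain with boundary, two bulk points already carry a conformal modulus. Aru
and Lupu \cite{AL} computed the two-point functions of the nested and of the
outermost CLE$_4$ gaskets. Jin, Sun and Wu \cite{JSW} have since derived
conformal block formulas for disk two-point functions at general $\kappa$, using
a spectral resolution that they treat in part formally. It is also now known that
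CLE$_4$ is the scaling limit of the critical random-cluster model with $q=4$, and
that the $n$-point connectivities of this model have conformally covariant limits
\cite{ADHLM}; that work gives no expression for them. Related exact results
concern a two-valued spin of the full-plane $4$-Potts model \cite{CX} and four
boundary points for $\kappa\in(4,8)$ \cite{Cai}. We know of no earlier formula
for the gasket connectivity of three or more bulk points in a domain with
boundary.

This paper has three main results. We determine all $n$-point gasket functions
of CLE$_4$, for every $n$. We evaluate the three-point functions in closed form.
Both rest on an identity between CLE$_4$ observables and tau functions whose
local monodromies are elliptic.

\medskip
To state them, let $\Gamma$ be a nested CLE$_4$ in a simply connected domain
$D\neq\C$. The \emph{gasket} of $\gamma\in\Gamma\cup\{\partial D\}$ is the closure
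of its interior $\Int\gamma$, with the interiors of all loops inside $\gamma$
removed. The gasket of $\partial D$ is the outermost one and has generation $1$.
By \cite[Proposition 4.2]{AL} there is $C_*\in(0,\infty)$ such that, in the unit
disk,
\begin{equation}\label{eq:onepoint}
\P\big(\text{the outermost gasket meets }\D(0,r)\big)\sim C_*r^{1/8},\qquad r\to0.
\end{equation}
Fix distinct points $\bz=(z_1,\dots,z_n)$ of $D$, with $n\ge2$. The
\emph{renormalised probability} of a family of events $E(\eps_1,\dots,\eps_n)$ is
\[
\lim_{\max_j\eps_j\to0}\ C_*^{-n}(\eps_1\cdots\eps_n)^{-1/8}\,
\P\big(E(\eps_1,\dots,\eps_n)\big).
\]

A \emph{lamination} is a finite family of disjoint, non-contractible simple loops
in $D\setminus\bz$, taken up to isotopy. It is \emph{macroscopic} if every loop
surrounds at least two marked points. Let $\Lambda$ be the macroscopic lamination
formed by the loops of $\Gamma$ that surround at least two marked points. Let
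$\ell_j$ be the outermost loop that surrounds $z_j$ and no other marked point,
and let $K_j$ be the gasket of the loop (or boundary) just outside $\ell_j$. For
a macroscopic $L$, set
\[
E_L=\{\Lambda=L,\text{ and }K_j\text{ meets }\D(z_j,\eps_j)\text{ for every }j\}.
\]
We write $L_k$ for the lamination made of $k$ loops parallel to $\partial D$, so
that $L_0=\emptyset$.

For a representation $\rho:\pi_1(D\setminus\bz)\to\SU$, put
$w_L(\rho)=\prod_{\gamma\in L}\frac12\Tr\rho(\gamma)$. We describe $\rho$ by the
images $M_1,\dots,M_n$ of standard generators, and write $e^{\pm2\pi i\theta_j}$
for the eigenvalues of $M_j$. Let $\tau_D(\bz;\rho)$ be the Jimbo--Miwa--Ueno tau
function of the Fuchsian system with monodromy $\rho$ on the Schottky double of
$D$. Its precise definition, given in Theorem \ref{thm:deftau}, involves no
probability.

The representations with all $M_j$ traceless, i.e.\ all $\theta_j=1/4$, form a
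product of spheres $\cX=(S^2)^n$. Let $\Pi_m$ be the orthogonal projection of
$L^2(\cX)$ onto polynomials of degree at most $m$. Every conjugation invariant
polynomial $p$ on $\cX$ is, in a unique way, a finite sum $\sum_L[p]_Lw_L$ over
macroscopic laminations (Proposition \ref{prop:basis}).

\begin{theorem}[Multipoint correlations of CLE$_4$ gaskets]\label{thm:main}
For every $n\ge2$ and every macroscopic lamination $L$, the renormalised
probability $G_L$ of $E_L$ exists. These numbers satisfy
\begin{equation}\label{eq:gen}
\sum_LG_L\,w_L(\rho)=\tau_D(\bz;\rho)\qquad\text{for all }\rho\in\cX,
\end{equation}
and they are given by
\begin{equation}\label{eq:inv}
G_L=\lim_{m\to\infty}\big[\Pi_m\tau_D(\bz;\cdot)\big]_L ,
\end{equation}
with an error that decays faster than any exponential in $m$. Moreover, the
renormalised probability that all the disks $\D(z_j,\eps_j)$ are met
\begin{itemize}
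\item by the outermost gasket is $G^{\rm simp}=G_\emptyset$;
\item by one gasket of generation $k+1$ is $G_{L_k}$;
\item by one gasket of any generation is $G^{\rm nest}=\sum_{k\ge0}G_{L_k}$.
\end{itemize}
\end{theorem}

For three points the answer is elementary. Let $d_{ij}$ be the hyperbolic
distance (curvature $-1$) between $z_i$ and $z_j$. Let
$g_{ij}=-\log\tanh(d_{ij}/2)$, which is $2\pi$ times the Green's function of
\cite{AL}. A hat denotes multiplication by $\prod_j\CR(z_j,D)^{1/8}$.

\begin{theorem}[Three-point correlations of nested CLE$_4$]\label{thm:nest}
For $n=3$,
\[
\widehat G^{\rm nest}=\Big(1+e^{-(d_{12}+d_{13}+d_{23})/2}\Big)^{1/2}
\prod_{i<j}\big(1-e^{-2d_{ij}}\big)^{-1/8}.
\]
Replacing the plus sign in the first factor by a minus sign gives
$\sum_k(-1)^k\widehat G_{L_k}$.
\end{theorem}

\begin{theorem}[Three-point correlations of the simple CLE$_4$]\label{thm:simp}
Let $n=3$. For $\{i,j,k\}=\{1,2,3\}$, define $v_k\ge0$ by
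$\cosh v_k=(\cosh d_{ij}-e^{-d_{ik}-d_{jk}})/\sinh d_{ij}$. Then
\[
2\,\widehat G^{\rm simp}=\sum_{k=1}^3
\frac{\cosh(v_k/4)}{\big[(1-e^{-2d_{ik}})(1-e^{-2d_{jk}})\big]^{1/8}}
-\prod_{i<j}\cosh\frac{g_{ij}}4+\prod_{i<j}\sinh\frac{g_{ij}}4 .
\]
\end{theorem}

These formulas can be compared with known ones.
\begin{itemize}
\item For $n=2$ we obtain $\widehat G^{\rm nest}=e^{g_{12}/4}$ and
$\widehat G^{\rm simp}=(1-e^{-2d_{12}})^{-1/8}=\cosh(g_{12}/2)^{1/4}$. These are
Theorems 1.1 and 1.2 of \cite{AL}, since
$\cosh(g_{12}/2)=\theta_3(q^{1/4})^2/\theta_2(q^{1/4})^2$ in their notation.
\item The half-sum and half-difference of the two formulas in Theorem
\ref{thm:nest} select the gaskets of odd and of even generation. These are the
continuum clusters of the wired and of the free $4$-Potts model.
\item For either parity, as the three points merge, the three-point function
divided by the square root of the product of the three two-point functions tends
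to $2^{1/4}$. This is the value of the Delfino--Viti constant at $q=4$
\cite{DV,ACSW}.
\end{itemize}

The identity \eqref{eq:gen} is the limit $\theta_j\to1/4$ of the following one.

\begin{theorem}[Topological correlators with elliptic monodromy]\label{thm:ell}
Let $c_j=\CR(z_j,\Int\ell_j)$. If $\theta_j\in(0,1/4)$ for all $j$, then
\[
\E\Big[w_\Lambda(\rho)\prod_{j=1}^n\cos(2\pi\theta_j)\,c_j^{-2\theta_j^2}\Big]
=\tau_D(\bz;\rho).
\]
\end{theorem}

The observables $w_\Lambda$ were introduced by Kenyon \cite{Ken}. Dub\'edat
\cite{Dub} identified their expectations with tau functions when the local
monodromies are \emph{unipotent}, and the SLE$_4$ martingale behind Lemma
\ref{lem:mart} is his; see \cite{DKP} for irregular singularities and \cite{GIL}
for the link with $c=1$ conformal blocks. The idea of reading probabilities off a
tau function through the lamination basis is due to Basok and Chelkak \cite{BC}.
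We use their coefficient bound, together with the crossing estimate of Bai and
Wan \cite{BW}.

In the unipotent case a loop around a single point has weight $1$, so the
observable cannot see whether that point is close to a gasket. Our contribution
is to treat elliptic monodromy, up to the critical value at which this weight is
$0$. The observable is then unbounded, which we handle by a multipoint moment
estimate. That estimate builds on the use of iterated two-valued sets and
exponential martingales in \cite{SSV} and \cite[Section 5]{AL}. The behaviour of
$\tau$ when the domain splits is controlled by the maximum principle.

For $n\ge4$ we do not claim an elementary formula, although for $n=4$ the nested
function reduces to finitely many values of $\tau$ (Corollary \ref{cor:four}). We
do not treat $\kappa\ne4$, nor the Ashkin--Teller iterations of \cite{AL}.

\medskip
Section \ref{sec:prelim} collects the standard inputs and three auxiliary
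results. Section \ref{sec:tau} constructs the tau function and computes it in the
cases we need. Section \ref{sec:cle} proves Theorem \ref{thm:ell}, and Section
\ref{sec:final} deduces the other theorems.

\section{Background and auxiliary results}\label{sec:prelim}

\subsection{Standard objects, notations and references}\label{sec:list}\

\para{Domains.}
The Green's function $g_U(z,w)\sim-\log|z-w|$ of an open set $U$ is zero between
different components. We put $\fg_U=\sum_{i<j}g_U(z_i,z_j)$, which decreases with
$U$. In the upper half-plane $\HH$, let $P_j(x)=2\,\mathrm{Im}z_j/|x-z_j|^2$. For
a Loewner chain with maps $f_t:\HH_t\to\HH$ and driving function $W_t$,
\begin{equation}\label{eq:had}
\partial_t\log\CR(z_j,\HH_t)=-P_j^2,\qquad
\partial_tg_{\HH_t}(z_i,z_j)=-P_iP_j,
\end{equation}
where $P_j$ is computed for the point $f_t(z_j)$ at $x=W_t$. The \emph{Loewner
vector fields} $(2/(z_j-x))_{j\le n}$, $x\in\R$, span $\C^n$ over $\R$, because
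the $2n$ functions $1/(z_j-x)$, $1/(\bar z_j-x)$ are linearly independent. The
Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and $\|\cdot\|$ is the operator
norm.

\para{One-point laws.}
Let $\gamma_1$ be the outermost CLE$_4$ loop around $0$ in $\D$. Let $T$ be the
exit time of a standard Brownian motion from $(-\pi,\pi)$, and $T^0$ its last
zero before $T$. By \cite{SSW} and \cite[Theorem 1.1]{ALS}, the pair
$(2\pi\ED(\gamma_1,\partial\D),-\log\CR(0,\Int\gamma_1))$ has the law of
$(T^0,T)$, where $\ED$ is the extremal distance. The variable $T-T^0$ is
independent of $T^0$ and has finite exponential moments of every order below
$1/2$. Also
\begin{equation}\label{eq:ssw}
\E\big[\CR(0,\Int\gamma_1)^{-2\theta^2}\big]=1/\cos(2\pi\theta),\qquad0\le\theta<1/4.
\end{equation}
By \eqref{eq:onepoint} and Koebe's theorem, in any simply connected $U\ni z$,
\begin{equation}\label{eq:onebound}
\P\big(\text{the outermost gasket meets }\D(z,\eps)\big)\le C\,(\eps/\CR(z,U))^{1/8}.
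\end{equation}

\para{The SLE$_4(-2)$ exploration.}
Let $B$ be a Brownian motion, and set
\[
X=2B,\qquad O_t=-2\,\mathrm{p.v.}\!\int_0^t\frac{ds}{X_s},\qquad W=O+X.
\]
The Loewner chain driven by $W$ is generated by a continuous curve and swallows
each fixed point in finite time. It can be coupled with a nested CLE$_4$ in $\HH$
with the following properties \cite{She,SW,MSW,ASW}.
\begin{itemize}
\item Each excursion of $X$ from $0$ traces an outermost loop. During the
excursion the curve is simple and stays off the earlier hull and off $\R$. The
interval between $O_t$ and $W_t$ is the image of the inner side of the part of
the loop traced so far.
\item At a stopping time at which $X=0$, the loops not yet traced form
conditionally independent nested CLE$_4$ in the components of the complement of
the curve.
\item With positive probability, the point $i$ is swallowed by the closing of a
loop around it.
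\end{itemize}

\para{Two-valued sets.}
We normalise the Gaussian free field (GFF) to have covariance $g_D$, so that the
height gap is $\pi$. We use the following facts about the two-valued set
$A_{-\pi/2,\pi/2}$ \cite{SS,ASW,AS}.
\begin{itemize}
\item Given this set and its labels, the field in each complementary component is
an independent zero boundary GFF plus $\pm\pi/2$.
\item The set is the closure of countably many level lines, drawn one after
another. The first is an SLE$_4(-1;-1)$ between any two chosen boundary points.
\item During the drawing, let $U_t$ be the complement of what has been drawn and
$h_t(z)$ the conditional mean of the field. Then $h_t(z)$ is a continuous
martingale bounded by $\pi/2$, with $d\langle h(z)\rangle_t=-d\log\CR(z,U_t)$ and
$d\langle h(z),h(w)\rangle_t=-dg_{U_t}(z,w)$.
\item Iterate the construction in every component, and let $V_k(z)$ be the
component of $z$ after $k$ rounds. The nested CLE$_4$ loops around $z$ are the
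boundaries $\partial V_k(z)$ at the successive rounds at which the height has
moved by $\pm\pi$ since the previous loop. These rounds are even.
\end{itemize}

\para{Laminations.}
The complexity $|L|$ is the minimal number of intersections of $L$ with a fixed
ideal triangulation of $D\setminus\bz$. The number of laminations with $|L|\le m$
is polynomial in $m$, and $w_L$ is a polynomial of degree at most $C_0|L|$ in the
entries of the $M_j$. We use three results.
\begin{itemize}
\item The $w_L$, over all laminations, form a basis of the conjugation invariant
polynomials on $\SL^n$ \cite[Theorem 12.3]{FG}.
\item For each $L$ there are a compact set $\mathcal K\subset\SL^n$ and $C>0$
such that the coefficient of $w_L$ in any such polynomial $p$ is at most
$C\sup_{\mathcal K}|p|$ in modulus. This is contained in the version of the main
theorem of \cite{BC} for the full representation variety.
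\item For every $R>0$, $\P(\Lambda=L)=O(R^{-|L|})$ \cite{BW}.
\end{itemize}

\para{Isomonodromic deformations.}
Let $Y'=YA$, where $A=\sum_aA_a/(z-\lambda_a)$ and $\sum_aA_a=0$. Suppose that
$Y=C_a(z-\lambda_a)^{\Theta_a}F_a(z)$ near $\lambda_a$, with $F_a$ holomorphic and
invertible. Then $Y$ has a local deformation, holomorphic in $(\lambda_a)$, that
preserves the monodromy, these local forms and $Y(\infty)$. It satisfies
\begin{equation}\label{eq:schl}
\partial_{\lambda_a}Y=-Y\frac{A_a}{z-\lambda_a},
\end{equation}
and the form $\frac12\sum_a\Res_{\lambda_a}(\Tr A^2)\,d\lambda_a$ is closed
\cite{JMU}.

\subsection{Separating the marked points by iterated two-valued sets}\label{sec:sep}

Let $N_j$ be the first even $k$ such that $V_k(z_j)$ contains no other marked
point, and put $D_j=V_{N_j}(z_j)$. Let $\cF$ be the $\sigma$-field generated by
the iteration and its labels, stopped in the domains $D_j$. These domains are
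disjoint and $\Lambda$ is $\cF$-measurable. Given $\cF$, the loops inside the
$D_j$ form independent nested CLE$_4$.

Since $N_j$ is even, there are two cases. Either $\partial D_j=\ell_j$, and we
call $z_j$ \emph{enclosed}. Or $\ell_j$ is the outermost loop around $z_j$ of the
ensemble in $D_j$, and we call $z_j$ \emph{free}. We write $r_j=\CR(z_j,D_j)$.

\begin{prop}\label{prop:sep}
For every $s\in(0,1/2)$, $\E\prod_jr_j^{-s}<\infty$.
\end{prop}

Let $Z_k=\prod_j\CR(z_j,D)/\CR(z_j,V_k(z_j))$ and $N=\max_jN_j$. The proposition
follows from two lemmas.

\begin{lemma}\label{lem:round}
For $s\in(0,1/2)$ there is $K<\infty$ such that $\E Z_k^s\le K^k$ for all $k$.
\end{lemma}

\begin{lemma}\label{lem:tail}
$\P(N\ge k)$ decays faster than any exponential.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
Take $s<s'<1/2$. By H\"older's inequality,
\[
\E Z_N^s\le\sum_k(\E Z_k^{s'})^{s/s'}\,\P(N=k)^{1-s/s'}<\infty,
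\]
and $\prod_j\CR(z_j,D)/r_j\le Z_N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Write $s=\beta^2/2$ with $\beta<1$, and let $b=\beta^2\tan^2(\beta\pi/2)$. During
the first round, consider the positive process
\[
\Xi_t=e^{b\fg_{U_t}}\prod_j\cos(\beta h_t(z_j))
\Big(\frac{\CR(z_j,D)}{\CR(z_j,U_t)}\Big)^{s}.
\]
By It\^o's formula, the drift of $d\Xi_t/\Xi_t$ is
\[
\sum_{i<j}\big(b-\beta^2\tan(\beta h_t(z_i))\tan(\beta h_t(z_j))\big)\,
dg_{U_t}(z_i,z_j).
\]
It is non-positive, because $|h_t|\le\pi/2$ and $g_{U_t}$ decreases. So $\Xi$ is
a supermartingale, and Fatou's lemma gives
$\E Z_1^s\le K:=e^{b\fg_D}\cos(\beta\pi/2)^{-n}$. The same bound holds
conditionally at each later round, since the components are treated independently
and $\fg$ only decreases.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
It suffices to treat two points. Let $x_k$ be the Green's function between $z_1$
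and $z_2$ after $k$ rounds. It is non-increasing, and it vanishes exactly when
the points are separated. Fix $\eta\in(0,1)$. By conformal invariance, each round
can be analysed in $\D$ with $z_1=0$ and $z_2=r\in(0,1)$.

An SLE$_4(-1;-1)$ from $1$ to $-1$ hits both boundary arcs at arbitrarily small
times. It therefore separates a neighbourhood of $1$ from $0$. Hence there is
$\delta>0$ such that, when $x_k\le\delta$, the conditional probability of
$x_{k+1}>0$ is at most $\eta$.

The values $x_k\in[\delta,x_0]$ correspond to $r$ in a compact interval. The
decrease of the Green's function in one round is a continuous and strictly
positive function of $r$. Hence there is $\delta'>0$ such that, when
$x_k\in[\delta,x_0]$, the conditional probability of $x_k-x_{k+1}<\delta'$ is at
most $\eta$.

In both regimes, the event $\{x_{k+1}>0,\ x_k-x_{k+1}<\delta'\}$ has conditional
probability at most $\eta$. If $x_k>0$, this event occurs in all but at most
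$x_0/\delta'$ of the first $k$ rounds. So
$\P(x_k>0)\le2^k\eta^{k-x_0/\delta'}$, and $\eta$ was arbitrary.
\end{proof}

\subsection{A one-point bound for macroscopic gaskets}

\begin{lemma}\label{lem:big}
Fix $c\in(0,1)$. For nested CLE$_4$ in $\D$, the probability that some gasket
meets $\D(0,r)$ and is not contained in $\D(0,c)$ is at most $C(c)\,r^{1/8}$.
\end{lemma}

\begin{proof}
Let $\gamma_0=\partial\D$, and let $\gamma_1,\gamma_2,\dots$ be the loops around
$0$. Given such a gasket $K$, take the largest $k$ with
$K\subset\overline{\Int\gamma_k}$. Then $\gamma_k\not\subset\D(0,c)$. Also
$\gamma_{k+1}$ meets $\D(0,r)$, because $K$ avoids $\Int\gamma_{k+1}$.

By Gr\"otzsch's theorem, $\gamma_k\not\subset\D(0,c)$ implies
$2\pi\ED(\gamma_k,\partial\D)\le C_1$, with $C_1=C_1(c)$. Extremal distance is
superadditive, and the successive pairs $(T_i^0,T_i)$ are independent. By
\eqref{eq:onebound}, the probability is therefore at most
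\[
Cr^{1/8}\sum_{k\ge0}\E\Big[e^{\sum_{i\le k}T_i/8};\ \sum_{i\le k}T_i^0\le C_1\Big]
\le Cr^{1/8}e^{MC_1}\sum_{k\ge0}\big(\E e^{T/8-MT^0}\big)^k
\]
for every $M>0$. Finally,
$\E e^{T/8-MT^0}=\E e^{(T-T^0)/8}\,\E e^{-(M-1/8)T^0}<1$ for large $M$.
\end{proof}

\subsection{The lamination basis for traceless monodromy}

\begin{prop}\label{prop:basis}
The $w_L$, with $L$ macroscopic, form a basis of the conjugation invariant
polynomials on $\cX$. For each $L$ there is $C$ such that
$|[p]_L|\le C^{m+1}\|p\|_{L^2(\cX)}$ whenever $\deg p\le m$.
\end{prop}

\begin{proof}
Expand $p$ in products of spherical harmonics. Replace each harmonic by the
corresponding homogeneous harmonic polynomial, evaluated at the traceless part of
$M_j$. This extends $p$ to an invariant polynomial $\tilde p$ on $\SL^n$. On any
fixed compact set, $|\tilde p|\le C^{m+1}\|p\|_{L^2}$. Now expand $\tilde p$ in
the lamination basis and restrict to $\cX$. Every lamination containing a loop
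around a single point drops out, since it carries a factor $\Tr M_j$. This gives
an expansion of $p$, and the bound of \cite{BC} applies to its coefficients.

It remains to prove uniqueness. Suppose that a combination $q$ of macroscopic
$w_L$ vanishes on $\cX$. The ideal generated by the $\Tr M_j$ is prime, and $\cX$
is Zariski dense in its zero set. So $q=\sum_jq_j\Tr M_j$, and by averaging over
$\SU$ we may take the $q_j$ invariant. The expansion of the right-hand side
contains no macroscopic lamination. Hence all coefficients of $q$ vanish.
\end{proof}

\section{Tau functions via a Riemann--Hilbert problem}\label{sec:tau}

In this section $U\neq\C$ is simply connected, $n\ge1$ and $\theta_j\in(0,1/4]$.
A \emph{frame} is a multivalued holomorphic function $Y:U\setminus\bz\to\SL$ with
the following properties.
\begin{enumerate}
\item[(a)] Continuation along $\gamma$ changes $Y$ into $\rho(\gamma)Y$.
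\item[(b)] Near $z_j$, each branch has the form
$Y=C_j(z-z_j)^{\theta_j\sigma_3}F_j(z)$, with $C_j\in\SU$ and $F_j$ holomorphic.
\item[(c)] $\|Y(z)\|\to1$ as $z\to\partial U$.
\end{enumerate}
A matrix in $\SL$ has norm at least $1$, with equality only if it is unitary.
Frames are conformally invariant. We write $A=Y^{-1}Y'$, which is single-valued.
When the marked points move, $\rho$ is carried along.

\begin{theorem}[Definition of the tau function]\label{thm:deftau}
A frame exists, and it is unique up to right multiplication by a constant in
$\SU$. There is a unique positive function $\tau_U(\bz;\rho)$ such that
\begin{enumerate}
\item[(i)] $\partial_{z_j}\log\tau_U=\frac12\Res_{z_j}\Tr A^2$ for every $j$;
\item[(ii)] $\widehat\tau_U:=\tau_U\prod_j\CR(z_j,U)^{2\theta_j^2}$ satisfies
$|\log\widehat\tau_U|\le\fg_U$.
\end{enumerate}
The function $\widehat\tau$ is conformally invariant.
\end{theorem}

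In particular $\tau_U=\CR(z_1,U)^{-2\theta_1^2}$ when $n=1$. If $U$ is an open
set with simply connected components, $\tau_U$ denotes the product over the
components that contain marked points, each with the restriction of $\rho$.

\begin{prop}[Continuity and factorisation]\label{prop:cont}
The function $\tau_U$ is continuous in $\rho$. If $U_k$ are decreasing simply
connected domains and the interior $U$ of $\bigcap_kU_k$ contains all the marked
points, then $\tau_{U_k}\to\tau_U$. Here $U$ need not be connected.
\end{prop}

\begin{prop}[Explicit values]\label{prop:values}
Let all $\theta_j=1/4$.
\begin{enumerate}
\item[(A)] If $M_j=e_ji\sigma_3$ with $e_j=\pm1$, then
$\widehat\tau=\exp(-\frac14\sum_{i<j}e_ie_jg_{ij})$.
\item[(B)] If $n=2$ and $(M_1,M_2)=(i\sigma_3,i\sigma_1)$, then
$\widehat\tau=(1-e^{-2d_{12}})^{-1/8}$. If $n=3$, the two representations
$(i\sigma_3,\pm i\sigma_3,i\sigma_1)$ give, in some order, the two values
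\[
\widehat\tau=\big[(1-e^{-2d_{13}})(1-e^{-2d_{23}})\big]^{-1/8}e^{\pm v_3/4}.
\]
\item[(C)] If $n=3$, the two representations $(i\sigma_1,i\sigma_2,\pm i\sigma_3)$
give, in some order, the two values
\[
\widehat\tau=\big(1\pm e^{-(d_{12}+d_{13}+d_{23})/2}\big)^{1/2}
\prod_{i<j}(1-e^{-2d_{ij}})^{-1/8}.
\]
\end{enumerate}
\end{prop}

The next three subsections prove these statements in turn.

\subsection{Frames and normalisation: proof of Theorem \ref{thm:deftau}}\

\para{Existence and uniqueness of frames.}
Take $U=\D$. The local models in (b) extend the flat bundle of $\rho$ to a
holomorphic $\SL$-bundle on a slightly larger disk. This bundle is trivial, and a
trivialisation gives a function $Y_0$ with (a) and (b). By spectral factorisation
\cite{WM}, $Y_0^*Y_0=F^*F$ on the unit circle, where $F$ is holomorphic in $\D$,
and continuous and invertible on $\overline\D$. Since $|\det F|=1$ on the circle,
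$\det F$ is constant, and we may take it to be $1$. Then $Y_0F^{-1}$ is a frame.

Let $Y$ and $\tilde Y$ be two frames. The matrix $C_j^{-1}\tilde C_j$ commutes
with $e^{2\pi i\theta_j\sigma_3}$, so it is diagonal. Thus $Y^{-1}\tilde Y$ is
single-valued and holomorphic in $U$. By (c) and the maximum principle it is
unitary everywhere, and hence constant.

\para{Reflection.}
For $U=\HH$, the rule $Y(z)=(Y(\bar z)^*)^{-1}$ extends $Y$ across
$\R\cup\{\infty\}$. Therefore $A=\sum_aA_a/(z-\lambda_a)$, where $\lambda_a$ runs
over the $z_j$ and $\bar z_j$. We have $\sum_aA_a=0$ and $\Tr A_a^2=2\theta_a^2$,
with the same exponent at $\bar z_j$ as at $z_j$. For $x\in\R$ the matrix $A(x)$
is anti-Hermitian and traceless, so $A(x)^2=-a(x)^2I$ with $a(x)=\|A(x)\|$.

Move the $z_j$ and the $\bar z_j$ symmetrically, and deform $Y$ as in
\eqref{eq:schl}. The deformed $Y$ and its reflection have the same monodromy,
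local forms and value at $\infty$, so they coincide by Liouville's theorem. Hence
the deformed $Y$ is again a frame. In particular, frames depend smoothly on $\bz$
and satisfy \eqref{eq:schl}.

\begin{lemma}\label{lem:max}
Every frame satisfies
\begin{equation}\label{eq:Ybound}
\|Y(z)\|\le\exp\sum_j\theta_jg_U(z,z_j).
\end{equation}
At points at hyperbolic distance at least $2$ from $\bz$, the norm of $A(z)dz$ in
the hyperbolic metric is at most $C_n\sum_jg_U(z,z_j)$. For $U=\HH$ and $x\in\R$,
\begin{equation}\label{eq:abound}
\Big|a(x)^2-\sum_j\theta_j^2P_j(x)^2\Big|\le3\sum_{i<j}\theta_i\theta_jP_i(x)P_j(x).
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $v$, the function $\log|Yv|$ is single-valued and subharmonic,
and it tends to $0$ at the boundary. Near $z_j$ it is at most
$-\theta_j\log|z-z_j|+O(1)$. The maximum principle gives \eqref{eq:Ybound}.

On the hyperbolic unit ball around $z$, Harnack's inequality then gives
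$\|Y(z)^{-1}Y(\cdot)\|\le e^{\delta}$, with $\delta=C\sum_jg_U(z,z_j)$. The
function $\langle v,Y(z)^{-1}Y(\cdot)v\rangle$ equals $1$ at the centre. By the
Borel--Carath\'eodory inequality, its derivative $\langle v,A(z)v\rangle$ has
hyperbolic norm $O(\delta)$. As $v$ is arbitrary, the second claim follows.

Let $U=\HH$ and $p_j=\theta_jP_j(x)$. At $x$, the inward normal derivative of
$\log|Yv|$ is $\langle v,iA(x)v\rangle$, and that of $g_\HH(\cdot,z_j)$ is
$P_j(x)$. So \eqref{eq:Ybound} gives $a\le\sum_jp_j$.

For a lower bound, choose $v$ in the kernel of the second row of $F_j(z_j)$. Then
$|Yv|=O(|z-z_j|^{\theta_j})$ near $z_j$. The maximum principle now gives
\[
\log|Yv|\le-\theta_jg_\HH(\cdot,z_j)+\sum_{i\ne j}\theta_ig_\HH(\cdot,z_i),
\]
and hence $a\ge p_j-\sum_{i\ne j}p_i$. Take $j$ with $p_j$ maximal, and let
$r=\sum_{i\ne j}p_i$. Then $a^2\ge p_j^2-2p_jr$ and $\sum_ip_i^2\le p_j^2+p_jr$.
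Together with the upper bound on $a$, this proves \eqref{eq:abound}.
\end{proof}

\para{Variation along a Loewner chain.}
Let $\mathcal T$ be the universal cover of the space of configurations of $n$
points in $\HH$. The closedness of the Jimbo--Miwa--Ueno form provides a positive
solution $\tau_\HH$ of (i) on $\mathcal T$, unique up to a constant factor. For a
conformal map $\phi:U\to\HH$, set
$\tau_U(\bz)=\prod_j|\phi'(z_j)|^{2\theta_j^2}\tau_\HH(\phi(\bz))$. This again
solves (i), because $\Tr A^2dz^2$ is a quadratic differential with leading
coefficient $2\theta_j^2$ at $z_j$.

With $H_a=\frac12\Res_{\lambda_a}\Tr A^2$, we have
\[
\tfrac12\Tr A(x)^2=\sum_a\Big(\frac{\theta_a^2}{(x-\lambda_a)^2}+\frac{H_a}{x-\lambda_a}\Big).
\]
Along a Loewner chain, $\dot\lambda_a=2/(\lambda_a-W_t)$ and
$\partial_t\log f_t'(z_j)=-2/(f_t(z_j)-W_t)^2$. Using \eqref{eq:had}, we get
\begin{equation}\label{eq:var}
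\partial_t\log\tau_{\HH_t}=2a(W_t)^2,\qquad
\partial_t\log\widehat\tau_{\HH_t}=2\Big(a(W_t)^2-\sum_j\theta_j^2P_j^2\Big).
\end{equation}
By \eqref{eq:abound} and $\theta_j\le1/4$, it follows that
\begin{equation}\label{eq:lip}
|\partial_t\log\widehat\tau_{\HH_t}|\le-\partial_t\fg_{\HH_t}.
\end{equation}

\para{Choice of the constant.}
Fix a point of $\mathcal T$. Take a system $\alpha$ of disjoint simple arcs
$\alpha_j:[0,1]\to\overline\HH$, where $\alpha_j$ goes from $\R$ to $z_j$ through
$\HH$. For $t\in[0,1)^n$, let $\varphi(t)$ and $\fg(t)$ be the values of
$\log\widehat\tau$ and $\fg$ in $\HH\setminus\bigcup_j\alpha_j[0,t_j]$, uniformised
hydrodynamically. By \eqref{eq:lip},
\[
|\varphi(t')-\varphi(t)|\le\fg(t)\qquad\text{whenever }t'\ge t\text{ coordinatewise}.
\]
By Beurling's estimate, $\fg(t)\to0$ as soon as $n-1$ of the coordinates tend to
$1$. Hence $\varphi$ has a limit $c(\alpha)$ as $t\to(1,\dots,1)$, and this limit
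can be computed from any $n-1$ of the arcs. Thus $c(\alpha)$ does not change when
a single arc is replaced.

Any two systems are connected by such replacements. Indeed, we may first make the
arcs polygonal, one at a time. A small isotopy can also be performed one arc at a
time. Finally, the braid group acts transitively on isotopy classes of systems,
and each standard generator changes only one arc. So $c$ is a function on
$\mathcal T$ alone, and $|\log\widehat\tau-c|\le\fg$.

Next, remove from $\HH$ a short vertical slit at $x\in\R$, and choose the arcs
disjoint from it. By \eqref{eq:lip}, the slit changes $\varphi(t)$ by at most
$\fg(t)$, so it does not change $c$. Thus $c$ is constant along the integral
curves of every Loewner vector field. These fields span the tangent space, so
compositions of their flows fill a neighbourhood of each point. Hence $c$ is
constant on $\mathcal T$. We choose the free factor so that $c=0$, and (ii)
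follows.

Two solutions of (i) and (ii) differ by a constant factor. This factor is $1$,
because $\fg$ can be made arbitrarily small by moving the points. Uniqueness also
shows that $\tau_U$ does not depend on $\phi$, which is the conformal invariance.
\qed

\subsection{Proof of Proposition \ref{prop:cont}}

Let $V$ be a component of $U$ that contains marked points. By Carath\'eodory's
theorem, $g_{U_k}(\cdot,z_j)\to g_U(\cdot,z_j)$ locally uniformly on
$V\setminus\bz$, and the conformal radii converge. The limit is zero if
$z_j\notin V$.

By \eqref{eq:Ybound}, the frames $Y_k$ of $U_k$ are locally bounded on
$V\setminus\bz$. The factors $F_j$ are then bounded near $z_j$, by the maximum
principle. Any subsequential limit satisfies (a), (b) and \eqref{eq:Ybound} in
$V$, so it is a frame of $V$. By uniqueness of frames, $\Tr A_k^2$ converges to
its counterpart in $V$. The argument still applies if the marked points, or the
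representation, vary along a convergent sequence.

By (i), it follows that $d\log\tau_{U_k}\to d\log\tau_U$ uniformly along any
smooth path of configurations in $U$. Take such a path ending at a configuration
with $\fg_U<\delta$. At its end, (ii) gives
$\limsup_k|\log\tau_{U_k}-\log\tau_U|\le2\delta$. The same bound therefore holds
at its start, and $\delta$ is arbitrary. Continuity in $\rho$ is proved in the
same way, with $U_k=U$. \qed

\subsection{The explicit calculations: proof of Proposition \ref{prop:values}}\

\para{Part (A).}
In $\D$, take $Y=e^{\psi\sigma_3}$, where
$\mathrm{Re}\,\psi=-\frac14\sum_je_jg_\D(\cdot,z_j)$. Then $\Tr A^2=2\psi'^2$, and
\begin{equation}\label{eq:res}
\Res_{z_j}\psi'^2=-\partial_{z_j}\Big(\tfrac18\log\CR(z_j,\D)
+\tfrac14\sum_{i\ne j}e_ie_jg_\D(z_i,z_j)\Big).
\end{equation}
Integrating (i) and using (ii) gives the claim.

\para{Part (B).}
Take $U=\D$ and $z_3=0$, and write $w=\sqrt z$, $w_j=\sqrt{z_j}$. Put
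\[
\psi=\psi_1\pm\psi_2,\qquad
\psi_j=\frac14\log\frac{(w_j-w)(1+\bar w_jw)}{(w_j+w)(1-\bar w_jw)},\qquad
Y=e^{\psi\sigma_3}z^{\sigma_1/4}.
\]
Near $0$ the function $\psi$ is odd in $w$. Hence
$z^{-\sigma_1/4}Y=\cosh\psi+z^{-\sigma_1/2}\sigma_3\sinh\psi$ is holomorphic in
$z$ there. So $Y$ is a frame, and the two signs give the two representations. We
have $\Tr A^2=2\psi'^2+1/(8z^2)$.

Now $\mathrm{Re}\,\psi_j=-\frac14\tilde g(\cdot,z_j)$, where
$\tilde g(z,z_j)=g_\D(w,w_j)-g_\D(w,-w_j)$ is a symmetric kernel. Its regular part
on the diagonal is $\log\tilde r(z_j)$, with
\[
\tilde r(z_j)=\frac{4|z_j|(1-|z_j|)}{1+|z_j|}=\CR(z_j,\D)\,(1-e^{-2d_{j3}}).
\]
So \eqref{eq:res} holds for $j=1,2$, with $\tilde g$ and $\tilde r$ in place of
$g_\D$ and $\CR$. This yields the stated formula with
$v_3=|\tilde g(z_1,z_2)|$. Omitting $\psi_2$ gives the case $n=2$.

It remains to identify $v_3$. Let $u=e^{-d_{13}-d_{23}}$, and let $d_\pm$ be the
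hyperbolic distances from $w_1$ to $\pm w_2$. The distance from $0$ to $w_j$ has
hyperbolic cosine $e^{d_{j3}}$, and the angle at $0$ is halved. The law of cosines
therefore gives $\cosh d_\pm=(1\mp R)/u$, where $R^2=1+u^2-2u\cosh d_{12}$.
Consequently
\[
\cosh d_+\cosh d_--1=\frac{2(\cosh d_{12}-u)}u,\qquad
\sinh d_+\sinh d_-=\frac{2\sinh d_{12}}u .
\]
Since $\cosh g=\coth d$ and $\sinh g=1/\sinh d$, the quotient of these two
expressions is $\cosh\tilde g(z_1,z_2)$, as required.

\para{Part (C).}
Take $U=\HH$. By continuity we may assume that the points form a non-degenerate
hyperbolic triangle. Let $o=\pm1$ be its orientation, $\alpha_a$ its angle at
$z_a$, $l_a$ the opposite side and $s$ its half-perimeter. Put $S_a=\sinh l_a$ and
$T_a=\sinh(s-l_a)$. All formulas below hold with the indices permuted cyclically.
The half-angle formulas read
\begin{equation}\label{eq:half}
\cos^2\frac{\alpha_1}2=\frac{T_1\sinh s}{S_2S_3},\qquad
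\sin^2\frac{\alpha_1}2=\frac{T_2T_3}{S_2S_3}.
\end{equation}
Let $Q_a(z)=(z-z_a)(z-\bar z_a)/(2\,\mathrm{Im}z_a)$, so that $Q_a=1/P_a$ on $\R$
and $Q_a'(z_a)=i$. Let $u_a=S_aQ_a$. The number $Q_b(z_1)$ has modulus
$\mathrm{Im}z_1\sinh d_{1b}$ and the same argument as
$(z_b-z_1)/(z_b-\bar z_1)$. So at $z_1$ we can write
\begin{equation}\label{eq:atz1}
u_1=0,\qquad u_2=ce^{-i\beta},\qquad u_3=ce^{i\beta},\qquad
\beta=o\alpha_1/2,\quad c\in\C\setminus\{0\}.
\end{equation}
It follows that
\begin{equation}\label{eq:conic}
u_1^2+u_2^2+u_3^2=2(u_2u_3\cos\alpha_1+u_3u_1\cos\alpha_2+u_1u_2\cos\alpha_3),
\end{equation}
since the difference of the two sides is a quartic vanishing at the six points
$z_a,\bar z_a$.

Fix $\eta=\pm1$, let $\delta=-\eta o$, and define
\[
k_1=\frac{2\eta T_1}{S_1}-1,\qquad
n_1=\frac{k_1u_1+u_2+u_3}{2\sqrt{T_1\sinh s}},\qquad
\omega_1=\frac{n_1}{Q_1\sqrt{Q_2}\sqrt{Q_3}},\qquad
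\Omega=\frac{\delta}{4i}\sum_a\omega_a\sigma_a .
\]
The square roots are positive on $\R$, and are continued to $\HH$ cut along three
arcs joining the marked points to $\R$. Let $Y$ solve $Y'=\Omega Y$ and equal $I$
at a real point. We claim that $Y$ is a frame, with $M_a=\pm i\sigma_a$.

On $\R$ the matrix $\Omega$ is anti-Hermitian, and it is $O(z^{-2})$ at infinity.
So (c) will follow once the monodromy is known to be unitary, and it is enough to
find the local form at $z_1$.

By \eqref{eq:half} and \eqref{eq:atz1}, $n_1(z_1)=c/\sqrt{S_2S_3}$. Thus
$e:=n_1/(\sqrt{Q_2}\sqrt{Q_3})$ equals $\pm1$ at $z_1$. The $\sigma_1$-component
of $\Omega$ therefore has a simple pole with residue
$\Theta=-\delta e\sigma_1/4$. Let $\mu=\sqrt{S_2T_3/(S_3T_2)}$ and $\eta'=\eta o$.
By \eqref{eq:half}, $k_2+1=2\eta'\mu^{-1}\sin\beta$ and
$k_3+1=2\eta'\mu\sin\beta$. So at $z_1$,
\[
e\,\frac{\omega_2}{\omega_3}=\frac{n_1n_2}{Q_2n_3}
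=\mu e^{i\beta}\,\frac{k_2e^{-i\beta}+e^{i\beta}}{e^{-i\beta}+k_3e^{i\beta}}
=\frac{\eta'+i\mu e^{i\beta}}{\eta'\mu e^{i\beta}-i}=i\eta'=-i\delta .
\]
Write $\xi=z-z_1$. Both $\omega_2$ and $\omega_3$ are $\xi^{-1/2}$ times a
holomorphic function. By the last display, $\omega_2+i\delta e\,\omega_3$ is
$\xi^{1/2}$ times a holomorphic function. Moreover,
\[
\omega_2\sigma_2+\omega_3\sigma_3=\tfrac12\sum_\pm
(\omega_2\pm i\delta e\,\omega_3)(\sigma_2\mp i\delta e\,\sigma_3),
\]
and the map $E\mapsto\xi^{-\Theta}E\,\xi^{\Theta}$ multiplies
$\sigma_2\mp i\delta e\,\sigma_3$ by $\xi^{\mp1/2}$. Hence
$\xi^{-\Theta}(\Omega-\Theta/\xi)\xi^\Theta$ is holomorphic at $z_1$, and so is
$\xi^{-\Theta}Y$. This gives (b), with $M_1=e^{2\pi i\Theta}=\pm i\sigma_1$, and
proves the claim.

We now compute $16a(x)^2=\sum_a\omega_a^2$. By \eqref{eq:conic} and
\eqref{eq:half},
\[
n_1^2=Q_2Q_3+\frac{S_1Q_1J_1}{4T_1\sinh s},\qquad
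J_1=(k_1^2-1)u_1+2(k_1+\cos\alpha_3)u_2+2(k_1+\cos\alpha_2)u_3 .
\]
In the sum $\sum_aS_aJ_a/(4T_a)$, the coefficient of $u_1$ receives
$T_1/S_1-\eta$ from $a=1$. It receives $\eta-T_1/S_1$ from each of $a=2,3$; for
instance, $k_2+\cos\alpha_3=2\eta T_2/S_2-2T_1T_2/(S_1S_2)$. Therefore
\[
16a^2=\sum_aP_a^2+\sum_{\rm cyc}\frac{\eta S_1-T_1}{\sinh s}\,P_2P_3 .
\]
Along a Loewner chain, \eqref{eq:had} gives $\partial_tl_1=S_1P_2P_3$. Also
$T_1/(S_1\sinh s)=\coth l_1-\coth s$. So \eqref{eq:var} becomes
\[
d\log\widehat\tau=-\frac18\sum_a\coth l_a\,dl_a+\frac{\cosh s+\eta}{4\sinh s}\,ds .
\]
This holds along all Loewner vector fields, and hence identically. We integrate,
and fix the constant by (ii) as all sides tend to infinity. The result is
\[
\widehat\tau=(1-\eta e^{-s})^{1/2}\prod_a(1-e^{-2l_a})^{-1/8}.
\]
Up to conjugation there are exactly two triples
$(\pm i\sigma_1,\pm i\sigma_2,\pm i\sigma_3)$. The two values of $\eta$ give
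different tau functions, so they account for both. \qed

\section{Tau functions in terms of CLE$_4$}\label{sec:cle}

In this section $\theta_j\in(0,1/4)$. Conditioning on $\cF$ and using
\eqref{eq:ssw}, we get
\begin{equation}\label{eq:cond}
\E\Big[\prod_j\cos(2\pi\theta_j)c_j^{-2\theta_j^2}\,\Big|\,\cF\Big]
=\prod_j\chi_j\,r_j^{-2\theta_j^2},
\end{equation}
where $\chi_j=1$ if $z_j$ is free and $\chi_j=\cos(2\pi\theta_j)$ if it is
enclosed. By Proposition \ref{prop:sep}, the variable
\[
\mathcal Z=e^{\fg_D}\prod_jc_j^{-2\theta_j^2}
\]
is therefore integrable. By Theorem \ref{thm:deftau}(ii), $\tau_U\le\mathcal Z$
for every $U\subset D$ with simply connected components that contains all the
$\Int\ell_j$.

Run the SLE$_4(-2)$ exploration in $\HH$ until the first time $\zeta$ at which a
marked point is swallowed. Then $X_\zeta=0$. Let $U$ be the complement of the
curve at time $\zeta$. Put $\mathsf w=\frac12\Tr\rho(\gamma)$ if a loop $\gamma$
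is completed at time $\zeta$, and $\mathsf w=1$ otherwise.

\begin{prop}\label{prop:step}
For $n\ge2$, $\tau_\HH(\bz;\rho)=\E[\mathsf w\,\tau_U(\bz;\rho)]$.
\end{prop}

We first deduce the theorem, and then prove the proposition.

\begin{proof}[Proof of Theorem \ref{thm:ell}]
As long as some component contains two or more marked points, choose one such
component. Map it to $\HH$ so that its marked point of lowest index goes to $i$,
and perform the step above in it.

This procedure terminates almost surely. Otherwise some set of at least two
points would stay together through infinitely many steps, and would be swallowed
all at once at each of them. At each such step there is a fixed positive
conditional probability that $i$ is swallowed by the closing of a loop. Infinitely
many loops would then surround these points, whereas $\Lambda$ is finite.

Consider the product of the weights $\mathsf w$ collected so far with the tau
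function of the current open set. By Proposition \ref{prop:step} it is a
martingale, and it is dominated by $\mathcal Z$. So its terminal value has
expectation $\tau_D$.

At the end, every loop of $\Lambda$ has been traced, and each $z_j$ is alone in a
component $U_j$. If $U_j=\Int\ell_j$, then the point $z_j$ contributes
$\cos(2\pi\theta_j)c_j^{-2\theta_j^2}$ to the terminal value. Otherwise it
contributes $\CR(z_j,U_j)^{-2\theta_j^2}$, which by \eqref{eq:ssw} is the
conditional expectation of that same quantity. Conditional independence of the
ensembles in the $U_j$ completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

For $t<\zeta$, let $Y_t$ be the frame in $\HH$ with marked points $f_t(\bz)$,
deformed as in \eqref{eq:schl}. Set
\[
\Psi_t=Y_t(O_t)^{-1}Y_t(W_t)\in\SU,\qquad
\mathcal M_t=\tfrac12\,\tau_{\HH_t}\Tr\Psi_t ,
\]
where $Y_t$ is continued along the real segment from $O_t$ to $W_t$. Then
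$\mathcal M_0=\tau_\HH$ and $|\mathcal M_t|\le\mathcal Z$. The proposition follows
by dominated convergence from the next two lemmas.

\begin{lemma}\label{lem:mart}
$\mathcal M$ is a local martingale on $[0,\zeta)$.
\end{lemma}

\begin{proof}
To avoid principal values, first replace $O$ by
\[
O^\eps_t=\int_0^to_s\,ds,\qquad o_s=-\frac{2X_s}{X_s^2+\eps^2},
\]
and $W$ by $W^\eps=O^\eps+X$. We use the Loewner chain driven by $W^\eps$, and
drop the superscript during the computation. By \eqref{eq:schl}, at fixed $z$,
\[
\partial_tY_t(z)=2Y_t(z)\,\frac{A(W)-A(z)}{z-W},
\]
which equals $-2Y_t(W)A'(W)$ at $z=W$. Since $Y''=Y(A^2+A')$, It\^o's formula
gives
\begin{align*}
d[Y_t(W)]&=Y_t(W)\big(A(W)(2\,dB+o\,dt)-2a(W)^2dt\big),\\
d[Y_t(O)]&=Y_t(O)\Big(oA(O)-\frac2X\big(A(W)-A(O)\big)\Big)dt .
\end{align*}
By \eqref{eq:var}, the term $-2a(W)^2dt$ cancels against the variation of $\tau$.
Hence
\[
d\mathcal M=\tau\Tr(\Psi A(W))\,dB
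+\frac\tau2\Big(o+\frac2X\Big)\Tr\big(\Psi(A(W)-A(O))\big)\,dt .
\]
After localisation, $A(W)-A(O)=O(|X|)$. As $o+2/X=2\eps^2/(X(X^2+\eps^2))$, the
drift is $O(\eps^2/(X^2+\eps^2))$. Its time integral tends to $0$ with $\eps$.

By the H\"older continuity of Brownian local time, $O^\eps\to O$ locally
uniformly. So the images of the marked points converge uniformly on compact
subsets of $[0,\zeta)$, and the stochastic integrals converge in probability. In
the limit, $\mathcal M_t=\mathcal M_0+\int_0^t\tau\Tr(\Psi A(W))\,dB$.
\end{proof}

\begin{lemma}
Almost surely, $\mathcal M_t\to\mathsf w\,\tau_U$ as $t\uparrow\zeta$.
\end{lemma}

\begin{proof}
The limit exists, because $\mathcal M$ is a dominated local martingale. By
Proposition \ref{prop:cont}, $\tau_{\HH_t}\to\tau_U$. If $\zeta$ is not the end of
an excursion of $X$, then zeros of $X$ accumulate at $\zeta$ from the left. At
these times $\Psi_t=I$, and the claim follows.

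Suppose now that a loop $\gamma$ is completed at time $\zeta$. Let $I_t$ be the
inner side of its traced part. As $t\uparrow\zeta$, the harmonic measure of $I_t$
in $\HH_t$ tends to $1$ locally uniformly in $\Int\gamma$. It tends to $0$ from
the marked points outside $\gamma$.

Let $\pi_t$ be the hyperbolic geodesic of $\HH_t$ joining the two ends of $I_t$.
It is the level line $1/2$ of this harmonic measure, so its hyperbolic distance
$\Delta_t$ from $\bz$ tends to infinity. By Lemma \ref{lem:max}, the integral of
$\|A\|$ along $\pi_t$ is $O(e^{-\Delta_t})$. Continuing $Y_t$ along $f_t(\pi_t)$
thus multiplies it on the right by $I+o(1)$.

Continuation along the real segment differs from this one by the monodromy of the
closed curve $I_t\cup\pi_t$, which acts on the left. Fix a closed topological disk
in $\Int\gamma$ whose interior contains the marked points inside $\gamma$. For $t$
close to $\zeta$, the region bounded by $I_t\cup\pi_t$ contains this disk and no
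other marked point. So the curve is freely homotopic to $\gamma$ in
$\HH\setminus\bz$, up to orientation. Hence $\Tr\Psi_t\to\Tr\rho(\gamma)$.
\end{proof}

\section{Renormalised multipoint correlation functions for CLE$_4$}\label{sec:final}

\subsection{General laminations: proof of Theorem \ref{thm:main}}\

\para{Existence of the limits.}
The gasket $K_j$ meets $\D(z_j,\eps_j)$ exactly when
$\dist(z_j,\ell_j)<\eps_j$. Given $\cF$, these events are independent. By
\eqref{eq:onebound}, the conditional probability $p_j$ of the $j$-th one is at
most $C(\eps_j/r_j)^{1/8}$.

If $z_j$ is enclosed, then $p_j=0$ for small $\eps_j$. If $z_j$ is free, then
$p_j\sim C_*(\eps_j/r_j)^{1/8}$, by \eqref{eq:onepoint} and conformal invariance.
Proposition \ref{prop:sep} and dominated convergence give
\begin{equation}\label{eq:GL}
G_L=\E\Big[\1_{\{\Lambda=L\}}\1_{\{\text{all }z_j\text{ free}\}}\prod_jr_j^{-1/8}\Big].
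\end{equation}
The same argument applies to the union of the $E_L$ over any set of laminations,
and gives the sum of the corresponding $G_L$.

\para{The generating function.}
Let $\rho\in\cX$. Apply Theorem \ref{thm:ell} and \eqref{eq:cond} to the
representation $(M_1^t,\dots,M_n^t)$, for which $\theta_j=t/4$, and let
$t\uparrow1$. Then $\chi_j\to\1_{\{z_j\text{ free}\}}$. By dominated convergence
and \eqref{eq:GL}, the expectation tends to $\sum_LG_Lw_L(\rho)$. By Proposition
\ref{prop:cont}, the tau function tends to $\tau_D(\bz;\rho)$. This proves
\eqref{eq:gen}.

\para{Inversion.}
The Cauchy--Schwarz inequality in \eqref{eq:GL} and Proposition \ref{prop:sep}
with $s=1/4$ give $G_L\le C\,\P(\Lambda=L)^{1/2}$. By \cite{BW},
$G_L=O(R^{-|L|})$ for every $R$. Split the sum \eqref{eq:gen} at $|L|=m/C_0$. The
first part is a polynomial of degree at most $m$, so it is fixed by $\Pi_m$. Since
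$|w_L|\le1$, the second part is $O(R^{-m})$ in $L^2(\cX)$, for every $R$.
Proposition \ref{prop:basis} now gives \eqref{eq:inv} with the stated rate.

\para{Events involving a single gasket.}
Let $R_0=\frac12\min_{i\ne j}|z_i-z_j|$, and take all $\eps_j<R_0$. Let
$\mathcal B_j$ be the event that $\D(z_j,\eps_j)$ meets a gasket of the ensemble
in $D_j$ which is either outermost or not contained in $\D(z_j,R_0)$.

Uniformise $D_j$ by $\D$, sending $z_j$ to $0$. Since $r_j\le\CR(z_j,D)$, Koebe's
estimates give a deterministic $c>0$ such that the preimage of $\D(0,c)$ lies in
$\D(z_j,R_0)$. If $\eps_j<r_j/8$, they also show that the image of
$\D(z_j,\eps_j)$ lies in $\D(0,4\eps_j/r_j)$. So Lemma \ref{lem:big} yields
$\P(\mathcal B_j\mid\cF)\le C(\eps_j/r_j)^{1/8}$, a bound which is trivial for
larger $\eps_j$.

Let $\mathcal G$ be the event that $\D(z_j,\eps_j)\subset D_j$ for all $j$. By
conditional independence and Proposition \ref{prop:sep},
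\begin{equation}\label{eq:bad}
\P\Big(\mathcal G^c\cap\bigcap_j\mathcal B_j\Big)
\le C\prod_j\eps_j^{1/8}\ \E\Big[\1_{\mathcal G^c}\prod_jr_j^{-1/8}\Big]
=o\Big(\prod_j\eps_j^{1/8}\Big).
\end{equation}

The interior of any loop of $\Gamma$ and the domain $D_j$ are either nested or
disjoint. So if a gasket $K$ of $\Gamma$ meets $D_j$, there are two possibilities.
\begin{itemize}
\item $K$ is a gasket of the ensemble in $D_j$, and lies in $\overline{D_j}$.
\item $z_j$ is free, $K=K_j$, and $K$ agrees inside $D_j$ with the outermost
gasket of that ensemble.
\end{itemize}
Suppose that $K$ meets all $n$ disks. Then every $\mathcal B_j$ occurs: either the
$j$-th disk meets $\partial D_j$, or one of the two cases above applies. On
$\mathcal G$ the first case is impossible, because $\overline{D_j}$ misses the
other disks. So on $\mathcal G$ we have $K=K_1=\dots=K_n$. This means that
$E_{L_k}$ occurs, where $k+1$ is the generation of $K$.

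Conversely, on $E_{L_k}$ a gasket of generation $k+1$ meets all the disks. By
\eqref{eq:bad}, the three events in the theorem thus have the same renormalised
probabilities as $E_\emptyset$, $E_{L_k}$ and $\bigcup_kE_{L_k}$. \qed

\subsection{Nested CLE$_4$ gaskets}

In the rest of the paper, each $M_j$ is one of the matrices $\pm i\sigma_a$. These
commute up to sign. So a loop surrounding a set $S$ of marked points has
monodromy $\pm\prod_{j\in S}M_j$, whatever its isotopy class. Its weight
$\frac12\Tr\rho$ is $0$ or $\pm1$, and the weight changes sign when one $M_j$ with
$j\in S$ does.

For $n=2$ and $(M_1,M_2)=(i\sigma_3,-i\sigma_3)$, a loop around both points has
weight $1$. By \eqref{eq:gen} and Proposition \ref{prop:values}(A),
$\widehat G^{\rm nest}=e^{g_{12}/4}$.

\begin{proof}[Proof of Theorem \ref{thm:nest}]
For the representations in Proposition \ref{prop:values}(C), a loop around exactly
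two points has weight $0$. A loop around all three has weight $+1$ for one
representation and $-1$ for the other. By \eqref{eq:gen}, the two tau functions
are $\sum_kG_{L_k}$ and $\sum_k(-1)^kG_{L_k}$. The first is the larger one, which
determines the signs.
\end{proof}

\begin{cor}\label{cor:four}
Let $n=4$, and consider only representations whose monodromy along $\partial D$ is
$I$. Let $t_0$ be the average of $\tau_D$ over those with all $M_j=\pm i\sigma_3$.
For a pairing $ab|cd$ of the four points, let $t_{ab|cd}$ be the average over
those with $M_a,M_b=\pm i\sigma_3$ and $M_c,M_d=\pm i\sigma_1$. Then
\[
2G^{\rm nest}=t_{12|34}+t_{13|24}+t_{14|23}-t_0 .
\]
\end{cor}

\begin{proof}
Let $b_{ab|cd}$ be the sum of the $G_L$ over the laminations made of a positive
even total number of loops around $\{a,b\}$ or $\{c,d\}$, together with any number
of loops parallel to $\partial D$.

In $t_{ab|cd}$, only loops of these three kinds have non-zero weight. Disjoint
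loops around $\{a,b\}$ and around $\{c,d\}$ have the same weight, because the
boundary monodromy is $I$. Changing the signs of $M_a$ and $M_c$ reverses this
weight. Hence $t_{ab|cd}=G^{\rm nest}+b_{ab|cd}$.

In $t_0$ all three pairings contribute, and loops belonging to different pairings
cannot be disjoint. Hence $t_0=G^{\rm nest}+b_{12|34}+b_{13|24}+b_{14|23}$.
\end{proof}

The term $t_0$ is given by Proposition \ref{prop:values}(A). The other terms have
monodromies of the type that Kitaev and Korotkin \cite{KK} solved with
hyperelliptic theta functions.

\subsection{Outermost CLE$_4$ gasket}

For $n=2$ and $(M_1,M_2)=(i\sigma_3,i\sigma_1)$, every non-empty lamination has
weight $0$. So $\widehat G^{\rm simp}=(1-e^{-2d_{12}})^{-1/8}$, by Proposition
\ref{prop:values}(B). For $n=3$ we use an inclusion--exclusion, modelled on the
one that relates spin correlations and connectivities in the $4$-Potts model.

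\begin{proof}[Proof of Theorem \ref{thm:simp}]
For $\{i,j,k\}=\{1,2,3\}$, let $b_k$ be the sum of the $G_L$ over the laminations
that consist only of a positive even number of loops around $\{z_i,z_j\}$.

Take $M_i=i\sigma_3$, $M_j=\pm i\sigma_3$ and $M_k=i\sigma_1$. Among macroscopic
loops, only those around $\{z_i,z_j\}$ have non-zero weight, and this weight
changes with the sign of $M_j$. Averaging \eqref{eq:gen} over the sign and using
Proposition \ref{prop:values}(B), we get
\[
\widehat G_\emptyset+\widehat b_k
=\big[(1-e^{-2d_{ik}})(1-e^{-2d_{jk}})\big]^{-1/8}\cosh(v_k/4).
\]
Now take $M_j=e_ji\sigma_3$ for all $j$. A loop around all three points has weight
$0$, and a loop around $\{z_i,z_j\}$ has weight $-e_ie_j$. Loops around different
pairs cannot be disjoint. Averaging over the eight sign vectors and using
Proposition \ref{prop:values}(A), we get
\[
\widehat G_\emptyset+\widehat b_1+\widehat b_2+\widehat b_3
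=\prod_{i<j}\cosh\frac{g_{ij}}4-\prod_{i<j}\sinh\frac{g_{ij}}4 .
\]
Subtracting this identity from the sum of the previous three gives the theorem.
\end{proof}

\begin{thebibliography}{ADHLM}

\bibitem[ACSW]{ACSW} M.~Ang, G.~Cai, X.~Sun, B.~Wu, Integrability of conformal
loop ensemble: imaginary DOZZ formula and beyond, arXiv:2107.01788.

\bibitem[AL]{AL} J.~Aru, T.~Lupu, Renormalised two-point functions of CLE$_4$
gaskets, arXiv:2604.15146.

\bibitem[ALS]{ALS} J.~Aru, T.~Lupu, A.~Sep\'ulveda, Extremal distance and
conformal radius of a CLE$_4$ loop, Ann. Probab. 50 (2022).

\bibitem[AS]{AS} J.~Aru, A.~Sep\'ulveda, Two-valued local sets of the 2D Gaussian
free field: connectivity, labels, and induced metrics, Electron. J. Probab. 23
(2018).

\bibitem[ASW]{ASW} J.~Aru, A.~Sep\'ulveda, W.~Werner, On bounded-type thin local
sets of the two-dimensional Gaussian free field, J. Inst. Math. Jussieu 18 (2019).

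\bibitem[ADHLM]{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers,
I.~Manolescu, Conformal invariance of the planar four-state Potts model and its
random-cluster representation, arXiv:2610.08507.

\bibitem[BW]{BW} T.~Bai, Y.~Wan, On the crossing estimates for simple conformal
loop ensembles, arXiv:2106.11088.

\bibitem[BC]{BC} M.~Basok, D.~Chelkak, Tau-functions \`a la Dub\'edat and
probabilities of cylindrical events for double-dimers and CLE(4), J. Eur. Math.
Soc. 23 (2021).

\bibitem[BPZ]{BPZ} A.~Belavin, A.~Polyakov, A.~Zamolodchikov, Infinite conformal
symmetry in two-dimensional quantum field theory, Nuclear Phys. B 241 (1984).

\bibitem[Cai]{Cai} G.~Cai, Boundary four-point connectivities of conformal loop
ensembles, arXiv:2603.28161.

\bibitem[CX]{CX} H.-B.~Chen, J.~Xia, Multi-point functions of a full-plane
two-state fuzzy $4$-Potts model, arXiv:2605.31374.

\bibitem[DV]{DV} G.~Delfino, J.~Viti, On three-point connectivity in
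two-dimensional percolation, J. Phys. A 44 (2011).

\bibitem[DKP]{DKP} H.~Desiraju, A.~Korzhenkova, E.~Peltola, Irregular SLE(4)
martingales and isomonodromic deformations, arXiv:2605.13802.

\bibitem[Dub]{Dub} J.~Dub\'edat, Double dimers, conformal loop ensembles and
isomonodromic deformations, J. Eur. Math. Soc. 21 (2019).

\bibitem[FG]{FG} V.~Fock, A.~Goncharov, Moduli spaces of local systems and higher
Teichm\"uller theory, Publ. Math. IH\'ES 103 (2006).

\bibitem[GIL]{GIL} O.~Gamayun, N.~Iorgov, O.~Lisovyy, Conformal field theory of
Painlev\'e VI, arXiv:1207.0787.

\bibitem[JMU]{JMU} M.~Jimbo, T.~Miwa, K.~Ueno, Monodromy preserving deformation of
linear ordinary differential equations with rational coefficients I, Physica D 2
(1981).

\bibitem[JSW]{JSW} S.~Jin, X.~Sun, B.~Wu, Disk 2-point functions for conformal
loop ensemble: a derivation from the SLE loop CFT, arXiv:2611.27767.

\bibitem[Ken]{Ken} R.~Kenyon, Conformal invariance of loops in the double-dimer
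model, Comm. Math. Phys. 326 (2014).

\bibitem[KK]{KK} A.~Kitaev, D.~Korotkin, On solutions of the Schlesinger equations
in terms of $\Theta$-functions, Int. Math. Res. Not. (1998).

\bibitem[MSW]{MSW} J.~Miller, S.~Sheffield, W.~Werner, CLE percolations, Forum
Math. Pi 5 (2017).

\bibitem[SSV]{SSV} L.~Schoug, A.~Sep\'ulveda, F.~Viklund, Dimensions of two-valued
sets via imaginary chaos, Int. Math. Res. Not. (2022).

\bibitem[Sch]{Sch} O.~Schramm, Scaling limits of loop-erased random walks and
uniform spanning trees, Israel J. Math. 118 (2000).

\bibitem[SS]{SS} O.~Schramm, S.~Sheffield, A contour line of the continuum
Gaussian free field, Probab. Theory Related Fields 157 (2013).

\bibitem[SSW]{SSW} O.~Schramm, S.~Sheffield, D.~Wilson, Conformal radii for
conformal loop ensembles, Comm. Math. Phys. 288 (2009).

\bibitem[She]{She} S.~Sheffield, Exploration trees and conformal loop ensembles,
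Duke Math. J. 147 (2009).

\bibitem[SW]{SW} S.~Sheffield, W.~Werner, Conformal loop ensembles: the Markovian
characterization and the loop-soup construction, Ann. of Math. 176 (2012).

\bibitem[WM]{WM} N.~Wiener, P.~Masani, The prediction theory of multivariate
stochastic processes I, Acta Math. 98 (1957).

\end{thebibliography}
\end{document}
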